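\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Sp}{\mathbb S^1}
\newcommand{\Ex}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\defeq}{\coloneqq}
\newcommand{\Pe}{\mathcal P}
\newcommand{\enf}{\mathcal F_k}
\newcommand{\nl}{\mathcal N_k}
\newcommand{\Hone}{\mathcal H^1}
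\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\title[The planar liquid drop model for every Riesz exponent]{The planar liquid drop model: minimality of disks and the sharp threshold for every Riesz exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider planar sets of prescribed area that minimize the sum of the perimeter and a repulsive interaction. For the Riesz kernel $|x|^{-s}$ and every $s\in(0,2)$ we show that (i) the disk is the unique minimizer up to the area at which it has the same energy as two distant disks of half the area; (ii) beyond that area there is no minimizer; and (iii) at every area the infimum is the energy of finitely many equal disks, infinitely far apart. This proves the liquid drop conjecture in the plane and answers a question of Muratov and Zaleski. The conclusions extend to a class of non-homogeneous kernels that contains the screened Coulomb potential of a thin film. The proof isolates a nonnegative defect in the interaction and bounds it from below, for connected sets, by means of a single Yukawa energy or of the moment of inertia.
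\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper determines the minimizers of the functional
\[
\mathcal E_s(E)\defeq \Pe(E)+\int_E\int_E\frac{\dd x\dd y}{|x-y|^s},\qquad 0<s<2,
\]
among sets $E\subset\R^2$ of finite perimeter with $|E|=m$. Here $\Pe$ is the De Giorgi perimeter (see \cite{Mag}), and sets that differ by a null set are identified. More generally, we treat
\[
\enf(E)\defeq\Pe(E)+\nl(E),\qquad \nl(E)\defeq\int_E\int_E k(|x-y|^2)\dd x\dd y,
\]
where the kernel $k\colon(0,\infty)\to(0,\infty)$ is \emph{admissible}, meaning that
\begin{itemize}
\item[(K1)] $k$ is convex, $\int_0^1k(t)\dd t<\infty$, and $k(t)\to0$ as $t\to\infty$;
\item[(K2)] $t\mapsto t\,k(t)$ is concave.
\end{itemize}
The functional $\mathcal E_s$ corresponds to the admissible kernel $k(t)=t^{-s/2}$.

These energies are planar versions of Gamow's model of the nucleus (see \cite{CMT} for a survey). They describe a uniformly charged phase, confined to a layer and held together by line tension, and the kernel records how the layer and its surroundings transmit the repulsion. Bare charges give $s=1$. In a thin film of high permittivity the repulsion is screened at short distances, and in suitable units it is given by the Keldysh potential $k(t)=\int_0^\infty e^{-h}(t+h^2)^{-1/2}\dd h$ (see \cite{Kel}). This kernel is admissible, and so are $\log(1+h^2/t)$ and $(t+h^2)^{-s/2}$ for $h>0$ and $0<s\leq2$.

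The liquid drop conjecture goes back to Choksi and Peletier \cite{CP}. It predicts that a ball minimizes as long as its energy does not exceed that of two distant balls of half the volume, and that no minimizer exists afterwards. For the Coulomb kernel in $\R^3$ it was proved by Chodosh and Gianocca \cite{CG}, and Gao and Zhang \cite{GZ} extended their theorem to nearby exponents. For general Riesz kernels, balls are known to minimize at small volume \cite{KM,BC,FFMMM}, and Frank and Nam \cite{FN} showed that a minimizer exists up to the conjectured threshold.

In the plane, Kn\"upfer and Muratov \cite{KM} proved the conjecture for sufficiently small $s$. Muratov and Zaleski \cite{MZ} reached the explicit range $s\leq0.034$, and asked whether the result holds on the whole interval $0<s<2$. Very recently Luo and Wei \cite{LW} settled the case $s=1$, using conformal maps and chord integrals.

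Our first theorem answers the question of \cite{MZ} affirmatively. We write $B[m]$ for a disk of area $m$.

\begin{theorem}\label{thm:riesz}
Let $0<s<2$ and
\[
m_*(s)\defeq\pi\left(\frac{(\sqrt2-1)\,\Gamma(2-\frac s2)\,\Gamma(3-\frac s2)}{\pi\,(1-2^{s/2-1})\,\Gamma(2-s)}\right)^{2/(3-s)}.
\]
If $0<m\leq m_*(s)$, then $B[m]$ is the only minimizer of $\mathcal E_s$ with area $m$, up to translations. If $m>m_*(s)$, then $\mathcal E_s$ has no minimizer with area $m$.
\end{theorem}

Homogeneity of the kernel plays no role in the proof. Theorem~\ref{thm:riesz} is a special case of the next result, which also computes
\[
e_k(m)\defeq\inf\big\{\enf(E)\colon |E|=m\big\}.
\]

\begin{theorem}\label{thm:general}
Let $k$ be admissible. There is exactly one $m_*>0$ with $\enf(B[m_*])=2\enf(B[m_*/2])$, and the following hold for every $m>0$.
\begin{enumerate}
\item The infimum $e_k(m)$ is attained if and only if $m\leq m_*$, and then only by disks.
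\item $e_k(m)=\min_{n\geq1}n\,\enf(B[m/n])$.
\item If a finite or countable family of sets of positive area satisfies $\sum_i|E_i|=m$ and $\sum_i\enf(E_i)=e_k(m)$, then it consists of finitely many disks of equal area.
\end{enumerate}
\end{theorem}

Both theorems rest on a geometric inequality, which does not assume minimality. It says that a connected set other than a disk has more nonlocal energy than a suitable mixture of families of equal disks with the same total area and perimeter. Connectedness is understood as indecomposability, which is recalled in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:geometric}
Let $E\subset\R^2$ be an indecomposable set of area $m\in(0,\infty)$ that is not a disk. Define $p>1$, the integer $n\geq1$, and $\tau\in[0,1)$ by
\begin{equation}\label{eqn:p}
p\defeq\frac{\Pe(E)}{\Pe(B[m])}=(1-\tau)\sqrt n+\tau\sqrt{n+1}.
\end{equation}
Then, for every admissible $k$,
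\begin{equation}\label{eqn:geometric}
\nl(E)>(1-\tau)\,n\,\nl\Big(B\Big[\frac mn\Big]\Big)+\tau\,(n+1)\,\nl\Big(B\Big[\frac m{n+1}\Big]\Big).
\end{equation}
\end{theorem}

\begin{remark}[Relationship with the Yukawa model]\label{rem:yukawa}
Our proof shares some features with the treatment of the Yukawa potential by Bronsard, DeMason and Topaloglu \cite{BDT}. Building on Muratov, Novaga and Simon \cite{MNS}, they split the interaction into a volume term, a multiple of the perimeter, and a nonnegative defect. They also replace homogeneity by monotonicity under dilations, and explicit formulas by a variational principle for the screened Dirichlet energy.

The splitting does not apply directly to a Riesz kernel, because its coefficients are then infinite. We use an analogous splitting at each interaction distance separately, which produces a nonnegative defect \emph{function} that does not depend on the kernel. A lower bound for the defect obtained from one kernel can then be transferred to all admissible ones. For $p\geq\sqrt2$ we use a Yukawa kernel whose screening length is matched to the thickness of $E$. For $p<\sqrt2$ we refine the splitting so that the defect vanishes on the disk, and we use the kernel $|x-y|^2$.
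\end{remark}

\begin{remark}[Comparison with earlier work]\label{rem:comparison}
For $s=1$, the conclusions of Theorem~\ref{thm:general} and the non-strict form of \eqref{eqn:geometric} are contained in \cite[Theorem 1.1 and Corollary 3.1]{LW}. There the inequality is deduced from the classification of minimizers. One step of that proof, \cite[Lemma 2.1]{LW}, already uses the sign of the defect, together with a diameter bound.

The problem is tightest in the range $1<s<2$, for which the cited works give no sharp threshold. Indeed, for a Riesz kernel and $p<\sqrt2$, inequality \eqref{eqn:geometric} reads
\[
1-\frac{\nl(E)}{\nl(B[m])}<\frac{1-2^{s/2-1}}{\sqrt2-1}\,(p-1),
\]
while for nearly circular ellipses the left-hand side is asymptotic to $\frac13s(2-s)(p-1)$. The ratio of the two coefficients is about $0.47$ at $s=1$, and it tends to about $0.80$ as $s\to2$.
\end{remark}

\begin{remark}
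Assumption (K2) cannot simply be dropped. The planar Yukawa kernel satisfies (K1), and by \cite{MNS} there are regimes in which its minimizers approach annuli.
\end{remark}

\section{Notation and Preliminaries}\label{sec:prelim}

Throughout, $E\subset\R^2$ has finite perimeter and $0<|E|<\infty$, and $k$ is admissible. The normalized covariogram of $E$ is
\[
c_E(r)\defeq\frac1{2\pi|E|}\int_{\Sp}|E\cap(E+r\omega)|\dd\omega,\qquad r\geq0.
\]
For a function $g$ on $(0,\infty)$ we set
\[
I_k(g)\defeq\int_0^\infty g(r)\,k(r^2)\,r\dd r,\qquad M_j(g)\defeq\int_0^\infty g(r)\,r^j\dd r.
\]
Polar coordinates in the variable $x-y$ give
\begin{equation}\label{eqn:moments}
\nl(E)=2\pi|E|\,I_k(c_E),\qquad M_1(c_E)=\frac{|E|}{2\pi},\qquad M_3(c_E)=\frac1\pi\inf_{z\in\R^2}\int_E|x-z|^2\dd x.
\end{equation}
We denote by $b$ the normalized covariogram of the unit disk. It vanishes on $[2,\infty)$, and
\begin{equation}\label{eqn:b}
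b(2\sin\phi)=1-\frac{2\phi+\sin2\phi}\pi\quad\text{for }0\leq\phi\leq\frac\pi2,\qquad M_1(b)=M_3(b)=\frac12.
\end{equation}

The proof of Theorem~\ref{thm:geometric} uses the shape of the kernel only through the following lemma.

\begin{lemma}[Properties of admissible kernels]\label{lem:kernel}
Let $\Phi(t)\defeq t\,k(t)$, and for $u,v>0$ let $\Psi(u,v)\defeq v\,k(v/u)=u\,\Phi(v/u)$. Let $g\geq0$ be bounded, of bounded support, and not almost everywhere zero.
\begin{enumerate}
\item $k$ is nonincreasing and $\Phi$ is nondecreasing. The function $\Psi$ is nondecreasing in each variable, and $\Psi(u,v)<\Psi(u',v')$ whenever $u<u'$ and $v<v'$.
\item If $M_{-1}(g)<\infty$, then $I_k(g)\leq\Psi\big(M_{-1}(g),M_1(g)\big)$.
\item $I_k(g)\geq\Psi\big(M_1(g)^2/M_3(g),\,M_1(g)\big)$.
\item For all $u,v>0$,
\[
I_k(g)\geq\Psi(u,v)\int_0^\infty g(r)\min\Big\{\frac rv,\frac1{ur}\Big\}\dd r.
\]
\end{enumerate}
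\end{lemma}

\begin{proof}
A convex function that tends to zero at infinity is nonincreasing, and a positive concave function on $(0,\infty)$ is nondecreasing. The two expressions for $\Psi$ then show that it is monotone in $u$ and in $v$. The strict inequality follows because $\Psi$ is positive and homogeneous of degree one. Item (ii) is Jensen's inequality for the concave function $\Phi$, the variable $r^2$ and the measure $g(r)\,r^{-1}\dd r$. Item (iii) is Jensen's inequality for the convex function $k$, the same variable and the measure $g(r)\,r\dd r$. Finally, (i) gives $k(r^2)\geq k(v/u)\min\{1,v/(ur^2)\}$, which implies (iv).
\end{proof}

Next we localize the boundary representation of \cite{BDT,MNS} at a single distance. Let $\nu_E$ be the outer unit normal on the reduced boundary $\partial^*E$, and put $H_y\defeq\{x\colon(x-y)\cdot\nu_E(y)<0\}$ for $y\in\partial^*E$.

\begin{proposition}[Boundary representation, cf.\ {\cite[Proposition 3.1]{BDT}}]\label{prop:defect}
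For every $r\geq0$,
\[
c_E(r)=1-\frac{\Pe(E)}{\pi|E|}\,r+\mathcal D_E(r),
\]
where
\[
\mathcal D_E(r)\defeq\frac1{2\pi|E|}\int_0^r\int_{\partial^*E}\int_{\Sp}\chi_{E\triangle H_y}(y+t\omega)\,|\nu_E(y)\cdot\omega|\dd\omega\dd\Hone(y)\dd t.
\]
In particular, the defect $\mathcal D_E$ is nonnegative and nondecreasing.
\end{proposition}

\begin{proof}
The function $z\mapsto|E\cap(E+z)|$ is the convolution of a bounded function with a $BV$ function. It is therefore Lipschitz, with gradient $\int_{\partial^*E}\chi_E(y+z)\nu_E(y)\dd\Hone(y)$ for almost every $z$. Hence, for almost every $t>0$,
\[
2\pi|E|\,c_E'(t)=\int_{\partial^*E}\int_{\Sp}\chi_E(y+t\omega)\,\nu_E(y)\cdot\omega\dd\omega\dd\Hone(y).
\]
With $H_y$ in place of $E$, the inner integral equals $-2$. Moreover,
\[
(\chi_E-\chi_{H_y})(y+t\omega)\,\nu_E(y)\cdot\omega=\chi_{E\triangle H_y}(y+t\omega)\,|\nu_E(y)\cdot\omega|.
\]
We integrate in $t$ and use $c_E(0)=1$.
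\end{proof}

The monotonicity of $\mathcal D_E$ also follows from the known Lipschitz bound for the covariogram, see \cite{Gal}.

A set $E$ is \emph{indecomposable} if it has no partition into two sets of positive area whose perimeters add up to $\Pe(E)$. We use two results of Ambrosio, Caselles, Masnou and Morel \cite[Theorem 1 and Corollary 1]{ACMM}. First, every $E$ has a finite or countable partition into indecomposable sets $E_i$ with $\Pe(E)=\sum_i\Pe(E_i)$. Second, an indecomposable planar set of finite area has the form
\begin{equation}\label{eqn:structure}
E=U_0\setminus\bigcup_{i\geq1}U_i,\qquad\Pe(E)=\sum_{i\geq0}\Hone(\partial U_i).
\end{equation}
Here the $U_i$ are the interiors of at most countably many rectifiable Jordan curves, and the \emph{holes} $U_i$, $i\geq1$, are pairwise disjoint subsets of $U_0$. We call $E$ a \emph{regular domain} if these curves are smooth, pairwise disjoint and finite in number.

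\begin{lemma}\label{lem:approx}
If $E$ is indecomposable, there are uniformly bounded regular domains $E_j$ such that $|E_j\triangle E|\to0$ and $\Pe(E_j)\to\Pe(E)$.
\end{lemma}

\begin{proof}
By \eqref{eqn:structure} we may assume that there are finitely many holes. Map the unit disk conformally onto each hole, and its exterior onto the exterior of $U_0$. The images of the circles $|z|=\rho$ are smooth Jordan curves. Since the boundaries are rectifiable, their lengths tend to $\Hone(\partial U_i)$ as $\rho\to1$ (see \cite[Theorem 6.8]{Pom}). These curves lie in pairwise disjoint open sets, and they bound the required domains.
\end{proof}

We close this section by reformulating Theorem~\ref{thm:geometric}. With the notation of \eqref{eqn:p}, let
\begin{equation}\label{eqn:cstar}
c_*\defeq(1-\tau)\,c_{B[m/n]}+\tau\,c_{B[m/(n+1)]}.
\end{equation}
Let $c_0$ be any bounded function of bounded support. By \eqref{eqn:moments}, inequality \eqref{eqn:geometric} is equivalent to
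\begin{equation}\label{eqn:goal}
I_k(g_E)>I_k(g_*),\qquad\text{where}\quad g_E\defeq c_E-c_0,\quad g_*\defeq c_*-c_0.
\end{equation}
We will choose $c_0$ so that $g_E$ and $g_*$ are both nonnegative. Since $k(\lambda^2\,\cdot)$ is admissible for every $\lambda>0$, we are also free to dilate $E$.

\section{Existence and shape of minimizers of \texorpdfstring{$\enf$}{F\_k}}\label{sec:minimizers}

Here we deduce Theorems~\ref{thm:riesz} and~\ref{thm:general} from Theorem~\ref{thm:geometric}, whose proof occupies the rest of the paper. Set
\[
N(m)\defeq\nl(B[m]),\qquad f(m)\defeq\enf(B[m])=2\sqrt{\pi m}+N(m),\qquad f(0)\defeq0.
\]
The only additional ingredient is that two unequal disks are never optimal. For Riesz kernels, compare \cite{KM,FN}.

\begin{lemma}\label{lem:pair}
If $m_1,m_2>0$, $m_1\neq m_2$ and $m=m_1+m_2$, then
\[
f(m_1)+f(m_2)>\min\{f(m),\,2f(m/2)\}.
\]
\end{lemma}

\begin{proof}
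Fix $z\neq0$. The function $u\mapsto|B[u]\cap(B[u]+z)|$ vanishes for $u\leq\pi|z|^2/4$. For larger $u$, write $|z|^2=(4u/\pi)\sin^2\phi$. By \eqref{eqn:b}, its first and second derivatives are then $1-2\phi/\pi$ and $\tan\phi/(\pi u)$. Integrating against $k(|z|^2)\dd z$ and using Tonelli's theorem, we find
\[
N(m)=\int_0^m(m-u)\,\frac{\Theta(u)}u\dd u,\qquad\Theta(u)\defeq2\int_0^{\pi/2}\Phi\Big(\frac{4u}\pi\sin^2\phi\Big)\dd\phi.
\]
The function $\Theta$ is concave and nondecreasing. Thus $\psi(u)\defeq uf''(u)=\Theta(u)-\frac12\sqrt{\pi/u}$ is concave and strictly increasing.

For $0\leq t\leq1$ let $m_\pm\defeq(1\pm t)m/2$ and $H(t)\defeq f(m_+)+f(m_-)$. For $t<1$ we have
\[
\frac2m(1-t^2)H''(t)=\big[\psi(m_+)+\psi(m_-)\big]-t\big[\psi(m_+)-\psi(m_-)\big],
\]
and the right-hand side is strictly decreasing in $t$. So $H''$ changes sign at most once, and only from positive to negative. As $H'(0)=0$, there is $t_0\in[0,1]$ such that $H$ is strictly increasing on $[0,t_0]$ and strictly decreasing on $[t_0,1]$. Consequently $H(t)>\min\{H(0),H(1)\}$ for $0<t<1$.
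\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
\textit{Step one: the threshold.} By \eqref{eqn:moments} and a change of variables,
\[
\frac{N(m)-2N(m/2)}m=2\pi\int_0^2\big(b(r)-b(\sqrt2\,r)\big)\,\Phi\Big(\frac{mr^2}\pi\Big)\frac{\dd r}r,
\]
which is positive and nondecreasing in $m$. It follows that the continuous function
\[
\frac{f(m)-2f(m/2)}{\sqrt m}=\sqrt m\;\frac{N(m)-2N(m/2)}m-2(\sqrt2-1)\sqrt\pi
\]
is strictly increasing, negative for small $m$, and positive for large $m$. Let $m_*$ be its zero.

\textit{Step two: families of disks.} Define $\bar e(m)\defeq\min_{n\geq1}nf(m/n)$. Since $nf(m/n)\geq2\sqrt{\pi nm}$, the minimum exists and $\bar e$ is continuous on $(0,\infty)$. The sum $\sum_{i=1}^Jf(m_i)$ attains its minimum on the simplex $\{m_i\geq0,\ \sum_im_i=m\}$, and by Lemma~\ref{lem:pair} the nonzero coordinates of a minimum point are equal. So this sum is at least $\bar e(m)$, and therefore $\bar e$ is subadditive. By continuity,
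\begin{equation}\label{eqn:subadditive}
\sum_if(m_i)\geq\sum_i\bar e(m_i)\geq\bar e(m)
\end{equation}
for every finite or countable family of positive numbers with sum $m$.

We claim that $\bar e(m)=f(m)$ if and only if $m\leq m_*$. For $m>m_*$ we have $\bar e(m)\leq2f(m/2)<f(m)$. For $m\leq m_*$ we have $f(m)\leq2f(m/2)$, and no $n\geq3$ is optimal. Indeed, in that case $2m/n<m_*$, so merging two of the $n$ disks would give a sum below $\bar e(m)$, contrary to \eqref{eqn:subadditive}.

\textit{Step three: arbitrary sets.} Let $E$ be as in Theorem~\ref{thm:geometric}. Adding the perimeters to both sides of \eqref{eqn:geometric} and using \eqref{eqn:p}, we get
\[
\enf(E)>(1-\tau)\,nf\Big(\frac mn\Big)+\tau\,(n+1)f\Big(\frac m{n+1}\Big)\geq\bar e(m).
\]
Now let $E$ be any set of area $m$, with indecomposable components $E_i$. Then
\[
\enf(E)\geq\sum_i\enf(E_i)\geq\sum_i\bar e(|E_i|)\geq\bar e(m).
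\]
As $k>0$, the first inequality is strict unless there is only one component. The second is strict unless all components are disks. Conversely, moving $n$ equal disks far apart shows that $e_k\leq\bar e$. This proves (ii), and together with the claim in Step two it proves (i).

For a family as in (iii), \eqref{eqn:subadditive} forces $\enf(E_i)=e_k(|E_i|)$ for each $i$, so every $E_i$ is a disk. If two of them had different areas, Lemma~\ref{lem:pair} would give a family violating \eqref{eqn:subadditive}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:riesz}]
For $k(t)=t^{-s/2}$, formulas \eqref{eqn:moments} and \eqref{eqn:b} give the known value (see \cite[Corollary 3.5]{KM})
\[
N(\pi R^2)=\frac{2\pi^2\,\Gamma(2-s)}{\Gamma(2-\frac s2)\,\Gamma(3-\frac s2)}\,R^{4-s}.
\]
Hence the solution of $f(m)=2f(m/2)$ is $m_*(s)$, and Theorem~\ref{thm:general}(i) applies.
\end{proof}

\section{Comparison for sets of large perimeter}\label{sec:large}

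This section establishes Theorem~\ref{thm:geometric} for $p\geq\sqrt2$. Let $K_0$ be the modified Bessel function of the second kind, and let
\[
Y_\alpha(z)\defeq\frac{\alpha^2}{2\pi}K_0(\alpha|z|),\qquad\text{so that}\quad(-\Delta+\alpha^2)Y_\alpha=\alpha^2\delta_0.
\]
The energy of this Yukawa kernel can be bounded from below by choosing a test function. Following Payne and Weinberger \cite{PW}, we take a function of the distance to the boundary.

We need the inequalities of Sz.-Nagy \cite{SzN} (see also \cite{Har}). If $U$ is the interior of a smooth Jordan curve of length $L$, then for almost every $t>0$ the level set $\{\dist(\cdot,\partial U)=t\}$ has length at most $(L-2\pi t)_+$ inside $U$, and at most $L+2\pi t$ outside $U$. By the coarea formula, every Borel function $h\geq0$ thus satisfies
\begin{equation}\label{eqn:nagy}
\begin{aligned}
\int_Uh(\dist(x,\partial U))\dd x&\leq\int_0^\infty h(t)\,(L-2\pi t)_+\dd t,\\
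\int_{\R^2\setminus U}h(\dist(x,\partial U))\dd x&\leq\int_0^\infty h(t)\,(L+2\pi t)\dd t.
\end{aligned}
\end{equation}

\begin{proposition}[Yukawa energy of connected sets]\label{prop:yukawa}
If $E$ is indecomposable and $\alpha>0$, then
\[
\int_E\int_EY_\alpha(x-y)\dd x\dd y\geq\frac{11}{36}|E|-\frac{0.0282}\alpha\,\Pe(E)-\frac{0.0474}{\alpha^2}.
\]
\end{proposition}

\begin{proof}
By scaling and Lemma~\ref{lem:approx}, we may assume that $\alpha=1$ and that $E$ is a regular domain, written as in \eqref{eqn:structure}. Put $L_i\defeq\Hone(\partial U_i)$. The function $Y_1*\chi_E$ minimizes
\[
Q(\varphi)\defeq\int_{\R^2}\big(|\nabla\varphi|^2+(\varphi-\chi_E)^2\big)\dd x
\]
over $H^1(\R^2)$, and the minimum equals $|E|-\int_E\int_EY_1(x-y)\dd x\dd y$. So it suffices to find $\varphi$ with
\begin{equation}\label{eqn:Q}
Q(\varphi)\leq\frac{25}{36}|E|+0.0282\sum_{i\geq0}L_i+0.0474.
\end{equation}

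Call a hole \emph{small} if $L_i\leq2\pi$, and \emph{large} otherwise. Let $F$ be the regular domain obtained from $E$ by filling the small holes. With $t=t(x)\defeq\dist(x,\partial F)$ and $v(t)\defeq(1-\frac{18}5t)_+$, define
\[
\varphi\defeq\frac16-\frac{v(t)^2}{36}\quad\text{in }F,\qquad\varphi\defeq\frac5{36}\,e^{-4t/3}\quad\text{in }\R^2\setminus F.
\]
This function is Lipschitz and belongs to $H^1(\R^2)$. Almost everywhere,
\[
|\nabla\varphi|^2+(1-\varphi)^2=\frac{25}{36}+h_1(t)\quad\text{in }F,\qquad|\nabla\varphi|^2+\varphi^2=h_2(t)\quad\text{in }\R^2\setminus F,
\]
where
\[
h_1(t)\defeq\Big(\frac1{25}+\frac5{108}\Big)v(t)^2+\frac{v(t)^4}{1296},\qquad h_2(t)\defeq\Big(\frac{25}{108}\Big)^2e^{-8t/3}.
\]
In the small holes we have $|\nabla\varphi|^2+\varphi^2\leq h_1(t)+\frac1{36}$. Therefore
\begin{equation}\label{eqn:Qsplit}
Q(\varphi)\leq\frac{25}{36}|E|+\frac{|F\setminus E|}{36}+\int_Fh_1(t(x))\dd x+\int_{\R^2\setminus F}h_2(t(x))\dd x.
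\end{equation}
Elementary integration gives
\begin{gather*}
\int_0^\infty h_1\dd t<0.0081,\qquad\int_0^\infty h_2\dd t<0.0201,\qquad2\pi\int_0^\infty t\,h_2\dd t<0.0474,\\
\int_0^\infty t\,h_1\dd t<0.003<\int_0^1t\,h_2\dd t.
\end{gather*}

In $F$, we bound $h_1(t(x))$ by the sum of $h_1(\dist(x,\partial U_i))$ over the boundary curves of $F$. In each component of $\R^2\setminus F$, the function $t(x)$ is the distance to the single curve that bounds this component. We can thus apply \eqref{eqn:nagy} to the last two terms of \eqref{eqn:Qsplit}, one curve at a time. The outer curve contributes at most
\[
L_0\int_0^\infty(h_1+h_2)\dd t+2\pi\int_0^\infty t\,h_2\dd t\leq0.0282\,L_0+0.0474.
\]
A large hole contributes at most
\[
L_i\int_0^\infty(h_1+h_2)\dd t+2\pi\int_0^\infty t\,h_1\dd t-2\pi\int_0^1t\,h_2\dd t\leq0.0282\,L_i.
\]
Finally, a small hole has area at most $L_i^2/(4\pi)\leq L_i/2$. Its share of the second term of \eqref{eqn:Qsplit} is then at most $L_i/72\leq0.0282\,L_i$. Summing these bounds gives \eqref{eqn:Q}.
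\end{proof}

We will take $\alpha=3/4$. The next lemma records what we need about the corresponding radial weight.

\begin{lemma}\label{lem:weight}
The function $w(r)\defeq\frac9{16}\,r\,K_0(\frac34r)$ satisfies
\[
w(r)\leq\frac{0.52}r\quad\text{for }r>0,\qquad\int_0^1w(r)\dd r<0.3,\qquad\int_0^1(1-r)\,w(r)\dd r<0.125.
\]
\end{lemma}

\begin{proof}
From $K_0(u)=\int_0^\infty e^{-u\cosh t}\dd t$ and $\cosh t\geq1+t^2/2$ we obtain
\[
u^2K_0(u)\leq\sqrt{\pi/2}\;u^{3/2}e^{-u}\leq\sqrt{\pi/2}\;(3/2)^{3/2}e^{-3/2}<0.52,
\]
which is the first bound. For $0<r\leq1$, let $z\defeq9r^2/64$ and $\Lambda\defeq\log(8/3)-\gamma_0\in(0,0.404)$, where $\gamma_0$ is Euler's constant. The series for $K_0$ reads
\[
K_0\big(\tfrac34r\big)=\Lambda-\log r+\sum_{j\geq1}\frac{z^j}{(j!)^2}\Big(\Lambda-\log r+1+\frac12+\dots+\frac1j\Big).
\]
The parenthesis is at most $j(\Lambda+1-\log r)$, and $\sum_{j\geq1}jz^j/(j!)^2\leq ze^{z/2}\leq0.16\,r^2$. Hence
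\[
K_0\big(\tfrac34r\big)\leq0.404-\log r+0.16\,r^2(1.404-\log r).
\]
Integrating, we get
\begin{align*}
\int_0^1w\dd r&\leq\frac9{16}\Big[\frac{0.404}2+\frac14+0.16\Big(\frac{1.404}4+\frac1{16}\Big)\Big]<0.3,\\
\int_0^1(1-r)\,w\dd r&\leq\frac9{16}\Big[\frac{0.404}6+\frac5{36}+0.16\Big(\frac{1.404}{20}+\frac9{400}\Big)\Big]<0.125.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geometric} for $p\geq\sqrt2$]
In this case $n\geq2$. Dilate $E$ so that $\Pe(E)=\pi|E|$. Then $|E|=4p^2/\pi\geq8/\pi$. We prove \eqref{eqn:goal} with $c_0(r)\defeq(1-r)_+$, by comparing both sides with $\Psi(u,v)$ for
\[
u\defeq0.054,\qquad v\defeq0.81\,u=0.04374.
\]

\textit{Step one: the disks.} Let $X$ be a random variable equal to $\sqrt n/p$ with probability $1-\tau$, and to $\sqrt{n+1}/p$ with probability $\tau$. By \eqref{eqn:p} and \eqref{eqn:cstar},
\[
\Ex X=1,\qquad c_*(r)=\Ex\,b(\pi Xr/2).
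\]
Proposition~\ref{prop:defect} gives $b(r)\geq1-2r/\pi$, so $g_*\geq0$. An integration by parts using \eqref{eqn:b} shows that
\[
\int_0^\infty\big(b(\pi r/2)-(1-r)_+\big)\frac{\dd r}r=1+\frac4\pi\int_0^{\pi/2}\log\Big(\frac4\pi\sin\phi\Big)\cos^2\phi\dd\phi=\frac12-\log\frac\pi2.
\]
Together with Frullani's formula and $M_1(b)=\frac12$, this yields
\[
M_{-1}(g_*)=\frac12-\log\frac\pi2-\Ex\log X,\qquad M_1(g_*)=\frac2{\pi^2}\,\Ex X^{-2}-\frac16.
\]
Since $n\geq2$, the variable $\log X$ takes values in an interval of length $\frac12\log\frac32$. Hoeffding's lemma \cite{Hoe} therefore gives
\[
\log\Ex X^t\leq t\,\Ex\log X+\delta t^2\quad\text{for all }t\in\R,\qquad\delta\defeq\frac18\Big(\frac12\log\frac32\Big)^2<0.00514.
\]
The choice $t=1$ gives $-\Ex\log X\leq\delta$, and then $t=-2$ gives $\Ex X^{-2}\leq e^{6\delta}<1.032$. Thus $M_{-1}(g_*)<0.0536<u$ and $M_1(g_*)<0.0425<v$. By Lemma~\ref{lem:kernel}(i) and (ii),
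\begin{equation}\label{eqn:large_upper}
I_k(g_*)\leq\Psi(u,v).
\end{equation}

\textit{Step two: the Yukawa defect of $E$.} We apply Proposition~\ref{prop:yukawa} with $\alpha=3/4$ and divide by $|E|$. This gives
\[
\int_0^\infty c_E\,w\dd r\geq\frac{11}{36}-0.0282\cdot\frac{4\pi}3-0.0474\cdot\frac{16}9\cdot\frac\pi8>0.154.
\]
Subtracting the last bound of Lemma~\ref{lem:weight}, we obtain
\begin{equation}\label{eqn:yukawa_defect}
\int_0^\infty g_E\,w\dd r>0.029.
\end{equation}

\textit{Step three: transfer to the kernel $k$.} By Proposition~\ref{prop:defect}, the function $g_E$ is nonnegative, and on $[0,1]$ it coincides with the nondecreasing function $\mathcal D_E$. Let
\[
\zeta(r)\defeq\min\Big\{\frac r{0.81},\frac1r\Big\},\qquad\xi\defeq w-0.52\,\zeta.
\]
Lemma~\ref{lem:weight} shows that $\xi\leq0$ on $[0.9,\infty)$. On $(0,0.9]$ the quotient $\xi(r)/r$ is decreasing, and it is positive near $0$. So there is $r_0\in(0,0.9]$ such that $\xi\geq0$ on $(0,r_0)$ and $\xi\leq0$ on $(r_0,\infty)$. Moreover,
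\[
\int_0^1\xi\dd r<0.3-0.52\Big(\frac12+\log\frac{10}9\Big)<0.
\]
Using the sign of $g_E$ and then its monotonicity on $[0,1]$, we find
\[
\int_0^\infty g_E\,\xi\dd r\leq\int_0^1g_E\,\xi\dd r\leq g_E(r_0)\int_0^1\xi\dd r\leq0.
\]
In view of \eqref{eqn:yukawa_defect}, this means that $\int_0^\infty g_E\,\zeta\dd r>0.029/0.52>u$. Since $\zeta(r)/u=\min\{r/v,1/(ur)\}$, Lemma~\ref{lem:kernel}(iv) gives $I_k(g_E)>\Psi(u,v)$. Combined with \eqref{eqn:large_upper}, this proves \eqref{eqn:goal}.
\end{proof}

\section{Comparison for sets of small perimeter}\label{sec:small}

It remains to prove Theorem~\ref{thm:geometric} for $1<p<\sqrt2$. The two sides of \eqref{eqn:geometric} agree when $E$ is a disk, so we now need a defect that vanishes on the disk. Let
\[
a(r)\defeq\frac4\pi\arcsin\frac r2,\qquad0\leq r\leq2.
\]

\begin{proposition}[A defect relative to the disk]\label{prop:lens}
If $|E|=\pi$ and $\Pe(E)=2\pi(1+\eta)$, then
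\[
c_E(r)\geq b(r)-\eta\,a(r)\qquad\text{for }0<r\leq2.
\]
\end{proposition}

No connectedness is required here. The proof compares $E$ with a lens by a monotone map, as in Knothe's proof of the Brunn--Minkowski inequality \cite{Kno}. Related comparisons with the disk at fixed perimeter were obtained in \cite{DHH} for convex sets and small $r$, and in \cite{FI,LYY} for fractional perimeters.

\begin{proof}
By approximation and rescaling we may assume that $E$ is a bounded polygonal set. Write $r=2\sin\phi$ with $0<\phi\leq\pi/2$. Fix $\omega\in\Sp$ parallel to no edge of $E$, and choose coordinates in which $\omega=(0,1)$. Let $u_0\defeq1-\cos\phi$, and consider the convex lens
\[
W\defeq\Big\{(u,v)\colon|u|\leq u_0,\ |v|\leq\tfrac12\lambda(u)\Big\},\qquad\lambda(u)\defeq2\sqrt{1-(|u|+\cos\phi)^2}.
\]
It satisfies $\lambda(0)=r$, $\Pe(W)=4\phi$ and $|W|=2\phi-\sin2\phi\leq\pi$.

Let $\ell(t)$ be the length of the slice $E_t\defeq\{y\colon(t,y)\in E\}$, and let $J(t)$ be the number of its intervals. The function $\ell$ is Lipschitz with compact support, and for almost every $t$,
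\begin{equation}\label{eqn:slice}
|E_t\setminus(E_t+r)|\leq\min\{\ell(t),\,rJ(t)\}.
\end{equation}
Since $|W|\leq|E|$, there are $t_1\leq t_2$ with $\int_{-\infty}^{t_1}\ell=\int_{t_2}^\infty\ell=|W|/2$. Define a continuous nondecreasing map $T\colon\R\to[-u_0,u_0]$ by
\[
\int_{-u_0}^{T(t)}\lambda=\int_{-\infty}^t\ell\quad(t\leq t_1),\qquad T=0\ \text{ on }[t_1,t_2],\qquad\int_{T(t)}^{u_0}\lambda=\int_t^\infty\ell\quad(t\geq t_2).
\]
The points $(T,\pm\lambda(T)/2)$ belong to $W$. So the support function $h_W$ of $W$ satisfies $h_W(\nu)\geq T(x_1)\nu_1+\frac12\lambda(T(x_1))|\nu_2|$ for all $x_1$ and $\nu$. Integrating over $\partial E$, and using the divergence theorem and the area formula, we get
\[
\int_{\partial E}h_W(\nu_E)\dd\Hone\geq\int_\R\ell\dd T+\int_\R J\,\lambda(T)\dd t\geq\int_\R\big(\ell\,T'+J\,\lambda(T)\big)\dd t.
\]
On $(t_1,t_2)$ the last integrand equals $rJ$. At points outside $[t_1,t_2]$ where $\ell>0$, we have $J\geq1$ and $\lambda(T)T'=\ell$, so the integrand is at least $\ell^2/\lambda(T)+\lambda(T)\geq2\ell$. The integral of $\ell$ outside $[t_1,t_2]$ is $|W|$. Hence \eqref{eqn:slice} implies
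\[
\int_{\partial E}h_W(\nu_E)\dd\Hone\geq|W|+|E\setminus(E+r\omega)|.
\]

We now average over $\omega$, rotating $W$ along with it. By Cauchy's formula, the mean of $h_W$ over $\Sp$ is $\Pe(W)/(2\pi)$. Therefore
\[
4\phi\,(1+\eta)\geq2\phi-\sin2\phi+\pi\big(1-c_E(r)\big),
\]
and by \eqref{eqn:b} this is the assertion.
\end{proof}

Connectedness enters through a bound on the moment of inertia, which prevents the new defect from being carried by large distances. We first state the bound for Jordan domains. Its proof is given in Appendix~\ref{sec:appendix}.

\begin{proposition}\label{prop:inertia}
Let $U$ be the interior of a smooth Jordan curve of length $2\pi$, and suppose that $d\defeq1-|U|/\pi\leq\frac12$. Then
\[
\inf_{z\in\R^2}\int_U|x-z|^2\dd x\leq\frac\pi2\Big(1-\frac d5-\frac{d^2}3\Big).
\]
\end{proposition}

\begin{lemma}\label{lem:M3}
If $E$ is indecomposable, $|E|=\pi$, and $\Pe(E)=2\pi p$ with $p<\sqrt2$, then
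\[
M_3(c_E)-M_3(b)\leq\frac{(p^2-1)(7p^2+20)}{30}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:approx} and rescaling, we may assume that $E$ is a regular domain. In the notation of \eqref{eqn:structure}, let $\Pe(U_0)=2\pi p_0$ and $|U_0|=\pi A$. Then $1\leq A\leq p_0^2\leq2$, so Proposition~\ref{prop:inertia} applies to $U_0/p_0$ with $d=1-A/p_0^2$. As $E\subset U_0$, we deduce from \eqref{eqn:moments} that
\[
M_3(c_E)\leq\frac{p_0^4}2\Big(1-\frac d5-\frac{d^2}3\Big)=\frac{7p_0^4+13p_0^2A-5A^2}{30}.
\]
The holes have total perimeter $2\pi(p-p_0)$, so $A\leq1+(p-p_0)^2$ by the isoperimetric inequality. Since $p_0(p-p_0)\leq2$, it follows that $p_0^2A\leq p_0^2+2p_0(p-p_0)\leq p^2$. Thus $M_3(c_E)\leq(7p^4+13p^2-5)/30$, and we subtract $M_3(b)=\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geometric} for $1<p<\sqrt2$]
Dilate $E$ so that $|E|=\pi$, and put $\eta\defeq p-1$. Then $n=1$, $\tau=\eta/(\sqrt2-1)$, and
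\[
c_*(r)=(1-\tau)\,b(r)+\tau\,b(\sqrt2\,r).
\]

\textit{Step one: reduction to three moments.} For $r_1\in(0,2]$, to be chosen below, we take $c_0\defeq b-q$ in \eqref{eqn:goal}, where
\[
q\defeq\eta\,a\quad\text{on }(0,r_1),\qquad q\defeq b\quad\text{on }[r_1,\infty).
\]
Proposition~\ref{prop:lens} shows that $g_E\geq0$. Applied to two disks of area $\pi/2$ at distance greater than $2$, it gives $b(\sqrt2\,r)\geq b(r)-(\sqrt2-1)a(r)$ for $r\leq2$. So $g_*\geq0$ as well.

By \eqref{eqn:moments}, Frullani's formula and Lemma~\ref{lem:M3},
\begin{equation}\label{eqn:small_moments}
\begin{aligned}
M_1(g_E)&=M_1(q),&\qquad M_3(g_E)&\leq M_3(q)+\frac{(p^2-1)(7p^2+20)}{30},\\
M_1(g_*)&=M_1(q)-\frac\tau4,&M_{-1}(g_*)&=M_{-1}(q)-\kappa\eta,
\end{aligned}
\end{equation}
where $\kappa\defeq\frac12(\sqrt2+1)\log2=0.836702\ldots$. In particular $M_1(g_*)<M_1(g_E)$. By Lemma~\ref{lem:kernel}(i)--(iii), inequality \eqref{eqn:goal} will follow for every admissible $k$ once we show that
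\begin{equation}\label{eqn:three}
M_{-1}(g_*)\,M_3(g_E)<M_1(g_E)^2.
\end{equation}

The moments of $q$ are computed by substituting $r=2\sin\phi$ and integrating by parts. For $j=-1$ one uses $\int_0^{\pi/2}\log(2\sin\phi)\dd\phi=0$ and $\int_0^{\pi/4}\log(2\sin\phi)\dd\phi=-G/2$, where $G=0.915965\ldots$ is Catalan's constant. The results are as follows.
\[
\renewcommand{\arraystretch}{1.7}
\begin{array}{c|ccc}
 & j=-1 & j=1 & j=3\\ \hline
\int_0^2a(r)\,r^j\dd r & 2\log2 & 2 & 5\\
\int_0^{\sqrt2}a(r)\,r^j\dd r & \frac{\log2}2+\frac{2G}\pi & \frac2\pi & \frac4\pi-\frac12\\
\int_{\sqrt2}^2b(r)\,r^j\dd r & \ \frac{2G+1}{2\pi}-\frac{1+\log2}4\ & \ \frac1\pi-\frac14\ & \ \frac4{3\pi}-\frac14
\end{array}
\]

\textit{Step two: the range $1<p\leq6/5$.} Choose $r_1=2$. Then \eqref{eqn:small_moments} gives $M_1(g_E)=2\eta$ and
\[
M_{-1}(g_*)=(2\log2-\kappa)\,\eta<0.55\,\eta,\qquad M_3(g_E)\leq\Big(5+\frac{(p+1)(7p^2+20)}{30}\Big)\eta<7.21\,\eta.
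\]
Since $0.55\cdot7.21<4$, inequality \eqref{eqn:three} holds.

\textit{Step three: the range $6/5<p<\sqrt2$.} Choose $r_1=\sqrt2$. Now \eqref{eqn:small_moments} gives
\begin{align*}
M_1(g_E)&=\frac1\pi-\frac14+\frac2\pi\,\eta\geq0.068+0.636\,\eta,\\
M_{-1}(g_*)&=\frac{2G+1}{2\pi}-\frac{1+\log2}4+\Big(\frac{\log2}2+\frac{2G}\pi-\kappa\Big)\eta\leq0.0275+0.093\,\eta,\\
M_3(g_E)&\leq\frac4{3\pi}-\frac14+\Big(\frac4\pi-\frac12\Big)\eta+\frac{(p^2-1)(7p^2+20)}{30}\leq4\eta-0.028.
\end{align*}
For the last inequality, note that the middle expression is convex in $\eta$, so it is enough to compare at the endpoints. At $\eta=1/5$ it equals $0.7702\ldots<0.772$, and at $\eta=\sqrt2-1$ it equals $1.6280\ldots<1.6288$. Consequently
\[
M_1(g_E)^2-M_{-1}(g_*)\,M_3(g_E)\geq0.005394-0.0209\,\eta+0.032496\,\eta^2.
\]
This quadratic is positive, because $0.0209^2<0.0005<4\cdot0.005394\cdot0.032496$. So \eqref{eqn:three} holds in this range too, and the proof of Theorem~\ref{thm:geometric} is complete.
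\end{proof}

\appendix
\section{The moment of inertia of a Jordan domain}\label{sec:appendix}

This appendix contains the proof of Proposition~\ref{prop:inertia}. Without the terms in $d$, the bound says that the disk has the largest moment of inertia at given perimeter, a statement that goes back to Hall \cite{Hal}. The improvement in terms of $d$ is needed in Section~\ref{sec:small}. We obtain it from Fourier series in arclength, as in Hurwitz's proof of the isoperimetric inequality.

Let $\av{\cdot}$ denote the mean over $\R/2\pi\mathbb Z$. Let $\gamma(\theta)=\sum_j\gamma_je^{ij\theta}$ parametrize $\partial U\subset\mathbb C$ counterclockwise by arclength, and translate $U$ so that $\av\gamma=0$. All sums below that involve the $\gamma_j$ omit the vanishing coefficient of index zero. The outer normal is $\nu=-i\gamma'=\sum_jj\gamma_je^{ij\theta}$. Parseval's identity gives $\sum_jj^2|\gamma_j|^2=1$ and $\sum_jj|\gamma_j|^2=\av{\gamma\cdot\nu}=|U|/\pi$. Hence
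\begin{equation}\label{eqn:fourier}
d=\sum_jj(j-1)|\gamma_j|^2,\qquad\e\defeq1-\av{|\gamma|^2}=\sum_j(j^2-1)|\gamma_j|^2\in[0,1].
\end{equation}
The coefficient $\gamma_{-1}$ contributes to $d$ but not to $\e$. The constraint $|\nu|=1$ nevertheless forces the following bound.

\begin{lemma}\label{lem:epsilon}
If $d\leq\frac12$, then $\e\geq d/7$.
\end{lemma}

\begin{proof}
Let $\mu\defeq|\gamma_{-1}|^2$. By \eqref{eqn:fourier} we have $2\mu\leq d\leq2\mu+2\e$, and in particular $\mu\leq\frac14$. Let $0\leq t\leq1$. Integrate $\nu$ against $z_1e^{-i\theta}+tz_2e^{i\theta}$, with suitable constants $z_1,z_2$ of modulus one. This gives
\[
|\gamma_1|+t\sqrt\mu\leq\av{|1+te^{i\theta}|}=\sum_{l\geq0}\binom{1/2}l^2t^{2l}\leq1+\Big(\frac4\pi-1\Big)t^2\leq1+\frac5{18}t^2.
\]
Here we used Parseval's identity for $(1+te^{i\theta})^{1/2}$, and the value $\av{|1+e^{i\theta}|}=4/\pi$. The choice $t=\frac95\sqrt\mu$ yields $|\gamma_1|\leq1-\frac9{10}\mu$. Therefore
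\[
\e\geq\frac34\sum_{|j|\geq2}j^2|\gamma_j|^2=\frac34\big(1-|\gamma_1|^2-\mu\big)\geq\frac34\,\mu\Big(\frac45-\frac{81}{100}\mu\Big)\geq\frac25\mu,
\]
and so $d\leq2\mu+2\e\leq7\e$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inertia}]
Let $F\defeq|\gamma|^2$ and $h\defeq\gamma\cdot\nu$. Then
\begin{equation}\label{eqn:Fh}
\av F=1-\e,\qquad\av h=1-d,\qquad F=h^2+\frac14(F')^2,\qquad\int_U|x|^2\dd x=\frac\pi2\av{Fh},
\end{equation}
where the last identity is the divergence theorem for the field $|x|^2x$.

We first bound the Fourier coefficient $F_1\defeq\av{Fe^{-i\theta}}=\sum_j\gamma_{j+1}\overline{\gamma_j}$. Since $|\gamma'|^2$ is constant, we have $\sum_jj(j+1)\gamma_{j+1}\overline{\gamma_j}=0$. Thus
\[
F_1=-\frac12\sum_{j\neq0,-1}(j+2)(j-1)\,\gamma_{j+1}\overline{\gamma_j}.
\]
For these indices $0\leq(j+2)(j-1)\leq j(j+1)$, and hence
\[
(j+2)^2(j-1)^2\leq(j^2-1)\big((j+1)^2-1\big).
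\]
The Cauchy--Schwarz inequality and \eqref{eqn:fourier} now give $|F_1|\leq\e/2$.

Write $\Var F\defeq\av{F^2}-\av F^2$, and similarly for $h$. By Parseval's identity and \eqref{eqn:Fh},
\[
\Var F\leq\frac14\av{(F')^2}+\frac32|F_1|^2\leq\av F-\av h^2-\Var h+\frac38\e^2.
\]
It follows that
\[
\av{Fh}\leq\av F\av h+\frac12\big(\Var F+\Var h\big)\leq1-\frac{d^2}2-\Big(\frac32-d\Big)\e+\frac3{16}\e^2.
\]
As $d\leq\frac12$, the right-hand side is decreasing in $\e\in[0,1]$. By Lemma~\ref{lem:epsilon} we may replace $\e$ with $d/7$, which gives
\[
\av{Fh}\leq1-\frac3{14}d-\frac{277}{784}d^2\leq1-\frac d5-\frac{d^2}3.
\]
The last identity in \eqref{eqn:Fh} concludes the proof.
\end{proof}

\begin{thebibliography}{FFMMM15}

\bibitem[ACMM01]{ACMM}
L.~Ambrosio, V.~Caselles, S.~Masnou, and J.-M.~Morel.
Connected components of sets of finite perimeter and applications to image processing.
\emph{J. Eur. Math. Soc.}, 3:39--92, 2001.

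\bibitem[BC14]{BC}
M.~Bonacini and R.~Cristoferi.
Local and global minimality results for a nonlocal isoperimetric problem on $\R^N$.
\emph{SIAM J. Math. Anal.}, 46:2310--2349, 2014.

\bibitem[BDT26]{BDT}
L.~Bronsard, K.~DeMason, and I.~Topaloglu.
The liquid drop model with a Yukawa potential: existence of minimizers and sharp stability of the ball.
arXiv:2608.19340, 2026.

\bibitem[CG26]{CG}
O.~Chodosh and M.~Gianocca.
No compromise in the liquid drop model.
arXiv:2608.11517, 2026.

\bibitem[CMT17]{CMT}
R.~Choksi, C.~B.~Muratov, and I.~Topaloglu.
An old problem resurfaces nonlocally: Gamow's liquid drops inspire today's research and applications.
\emph{Notices Amer. Math. Soc.}, 64:1275--1283, 2017.

\bibitem[CP11]{CP}
R.~Choksi and M.~A.~Peletier.
Small volume-fraction limit of the diblock copolymer problem: II. Diffuse-interface functional.
\emph{SIAM J. Math. Anal.}, 43:739--763, 2011.

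\bibitem[DHH+24]{DHH}
M.~Dannenberg, W.~Hagerstrom, G.~Hart, A.~Iosevich, T.~Le, I.~Li, and N.~Skerrett.
Buffon needle problem over convex sets.
arXiv:2411.16935, 2024.

\bibitem[FFMMM15]{FFMMM}
A.~Figalli, N.~Fusco, F.~Maggi, V.~Millot, and M.~Morini.
Isoperimetry and stability properties of balls with respect to nonlocal energies.
\emph{Comm. Math. Phys.}, 336:441--507, 2015.

\bibitem[FI26]{FI}
R.~L.~Frank and P.~Ivanisvili.
Sharp comparison between the perimeter and its fractional analogue in two dimensions.
arXiv:2609.14513, 2026.

\bibitem[FN21]{FN}
R.~L.~Frank and P.~T.~Nam.
Existence and nonexistence in the liquid drop model.
\emph{Calc. Var. Partial Differential Equations}, 60:Paper No. 223, 2021.

\bibitem[Gal11]{Gal}
B.~Galerne.
Computation of the perimeter of measurable sets via their covariogram. Applications to random sets.
\emph{Image Anal. Stereol.}, 30:39--51, 2011.

\bibitem[GZ26]{GZ}
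Z.~Gao and C.~Zhang.
The sharp mass threshold for the three-dimensional Riesz liquid-drop model near the Coulomb exponent.
arXiv:2611.30329, 2026.

\bibitem[Hal85]{Hal}
R.~R.~Hall.
A class of isoperimetric inequalities.
\emph{J. Analyse Math.}, 45:169--180, 1985.

\bibitem[Har64]{Har}
P.~Hartman.
Geodesic parallel coordinates in the large.
\emph{Amer. J. Math.}, 86:705--727, 1964.

\bibitem[Hoe63]{Hoe}
W.~Hoeffding.
Probability inequalities for sums of bounded random variables.
\emph{J. Amer. Statist. Assoc.}, 58:13--30, 1963.

\bibitem[Kel79]{Kel}
L.~V.~Keldysh.
Coulomb interaction in thin semiconductor and semimetal films.
\emph{JETP Lett.}, 29:658--661, 1979.

\bibitem[KM13]{KM}
H.~Kn\"upfer and C.~B.~Muratov.
On an isoperimetric problem with a competing nonlocal term I: The planar case.
\emph{Comm. Pure Appl. Math.}, 66:1129--1162, 2013.

\bibitem[Kno57]{Kno}
H.~Knothe.
Contributions to the theory of convex bodies.
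\emph{Michigan Math. J.}, 4:39--52, 1957.

\bibitem[LW26]{LW}
S.~Luo and J.~Wei.
On Gamow's liquid drop model in dimension two.
arXiv:2612.13277, 2026.

\bibitem[LYY+26]{LYY}
X.~Lin, D.~Yang, S.~Yang, W.~Yuan, and Y.~Zhang.
A sharp planar fractional isoperimetric inequality.
arXiv:2609.19052, 2026.

\bibitem[Mag12]{Mag}
F.~Maggi.
\emph{Sets of Finite Perimeter and Geometric Variational Problems}.
Cambridge University Press, 2012.

\bibitem[MNS25]{MNS}
C.~B.~Muratov, M.~Novaga, and T.~M.~Simon.
Euler's elastica functional as a large mass limit of a two-dimensional non-local isoperimetric problem.
arXiv:2508.18894, 2025.

\bibitem[MZ15]{MZ}
C.~B.~Muratov and A.~Zaleski.
On an isoperimetric problem with a competing non-local term: quantitative results.
\emph{Ann. Global Anal. Geom.}, 47:63--80, 2015.

\bibitem[Pom92]{Pom}
Ch.~Pommerenke.
\emph{Boundary Behaviour of Conformal Maps}.
Springer, 1992.

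\bibitem[PW61]{PW}
L.~E.~Payne and H.~F.~Weinberger.
Some isoperimetric inequalities for membrane frequencies and torsional rigidity.
\emph{J. Math. Anal. Appl.}, 2:210--216, 1961.

\bibitem[SN59]{SzN}
B.~Sz.-Nagy.
\"Uber Parallelmengen nichtkonvexer ebener Bereiche.
\emph{Acta Sci. Math. (Szeged)}, 20:36--47, 1959.

\end{thebibliography}

\end{document}
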